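\documentclass[10pt]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thmmain}}
\newtheorem*{maincor}{Corollary \ref{corquant}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{pnum}{\begin{enumerate}[label=(\roman*)]}{\end{enumerate}}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\SkA}{\mathsf{Sk}_{\cat{A}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}

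\begin{document}

\begin{center}
\textbf{\large Handlebody Skein Modules and Unitary Representations\\ of Mapping Class Groups: A Converse}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
The skein module of a genus $g$ handlebody for a unitary modular category is a projective unitary representation of the mapping class group. Its dimension is at most exponential in $g$, and the empty skein is fixed by the handlebody group. We prove a converse: For every $c$ and all sufficiently large $g$, an irreducible projective unitary representation of dimension at most $c^g$ with a handlebody invariant vector is a direct summand of a handlebody skein module, with one boundary label, of a unitary modular category. The category belongs to a finite list depending only on $c$. We are given one representation in one genus, and no gluing axiom is assumed. The main tool is an estimate for the angles between the fixed spaces of curve stabilizers, valid in every finite-dimensional unitary representation, that we deduce from the Hodge index theorem.
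\end{abstract}

\tableofcontents

\section{Introduction and summary}
A finite ribbon category $\cat{A}$ produces representations of handlebody groups in two ways: through the admissible skein modules of \cite{asm}, and through the ansular functor of \cite{mwansular}. M\"uller and Woike prove in \cite{mw} that the two agree up to a background charge. Suppose that $\cat{A}$ is a \emph{unitary modular category}, so in particular semisimple. Then there is no background charge, and both constructions give the classical skein module $\SkA(H_g;X)$ of the genus $g$ handlebody $H_g$ with one boundary disk labeled by $X\in\cat{A}$. Let $\Sigma_g$ be the complement of this disk in $\partial H_g$. The action of the handlebody group $\Map(H_g)$ extends to a unitary representation of the usual central extension $G_g$ of the mapping class group $\Map(\Sigma_g)$, the \emph{quantum representation} \cite{rt,turaev}.

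Which representations arise in this way? There are complete answers if one is given representations for \emph{all} surfaces or handlebodies, together with a category of labels and gluing isomorphisms. These are the classifications of ansular functors \cite{mwansular}, of modular functors \cite{bw} and of once-extended topological field theories \cite{bdsv,lim}. They do not say whether the gluing axioms select a small class of representations, or whether the mapping class group enforces them by itself.

For a \emph{single} representation, the known classifications concern much smaller dimensions. Linear ranges are treated in \cite{fh,korkmaz,kszz}. Kim and Wan \cite{kw} show that irreducible representations of polynomial dimension factor, in large genus, through the symplectic group. Non-trivial unitary representations only begin in exponential dimension \cite{brevidelli}, and this is also where the quantum representations are found.

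In this article we show that, in the exponential range, the presence of an `empty skein' in one sufficiently large genus already forces the modular category to exist. Some notation is needed for the statement. Fix a meridian $a$ of a handle, and let $N\subset\Map(H_g)$ be the group generated by sliding, twisting and exchanging the two feet of this handle. For a unitary representation $V$ of $G_g$, let $e$ be the orthogonal projection onto the fixed space $V^N$. Let $T$ be the Dehn twist about a curve meeting $a$ once. Finally, $\sgn$ is a character of $G_g$ of order two that is invisible in the projective representation. Precise definitions are in Section~\ref{secprelim}.

\begin{mainthm}[Classification result]
For every $c>1$ there are an integer $g_0$ and a finite list of unitary modular categories with the following property. Let $g\ge g_0$, and let $V$ be an irreducible finite-dimensional unitary representation of $G_g$ that satisfies one of these conditions:
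\begin{pnum}
\item $\dim V\le c^g$, and $V$ contains a non-zero vector fixed by $\Map(H_g)$.
\item $\dim V^N\ge c^{-1}\dim V$.
\item $\|eTe\|^2\ge c^{-1}$.
\end{pnum}
Then $V$ or $V\otimes\sgn$ is a direct summand of $\SkA(H_g;X)$ for a category $\cat{A}$ on the list and a simple object $X\in\cat{A}$. Moreover,
\[
\|eTe\|^{-2}=\dim\cat{A}\ ,\qquad \dim V=(\dim\cat{A})^{g}\exp\big(O(\sqrt g)\big)\ ,
\]
and the number of isomorphism classes of such $V$ is bounded independently of $g$.
\end{mainthm}

Here $\dim\cat{A}$ is the global dimension. The conclusion is an isomorphism of representations in the given genus. In particular, $V$ occurs in the restriction of a unitary representation of $G_n$ for every $n\ge g$, and the representations in question admit no continuous families.

The hypotheses hold in the expected examples. Condition (i) holds for every irreducible summand of $\SkA(H_g;I)$ onto which the empty skein projects non-trivially. Condition (ii) holds for summands filling all but a vanishing proportion of $\SkA(H_g;X)$, see Proposition~\ref{propconverse}.

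Condition (iii) involves a single matrix coefficient and no bound on the dimension. It leads to a quantization statement for arbitrary unitary representations, reminiscent of the one for the index of subfactors \cite{jones}:

\begin{maincor}
Let $\eps>0$. For all sufficiently large $g$ and every finite-dimensional unitary representation of $G_g$, each eigenvalue of $eTe$ of absolute value at least $\eps$ is equal to $\pm(\dim\cat{A})^{-1/2}$ for a unitary modular category $\cat{A}$.
\end{maincor}

The proof rests on Theorem~\ref{thmangle}: in every finite-dimensional unitary representation, the fixed spaces of the stabilizers of two neighboring curves are almost orthogonal modulo the invariant vectors. We obtain this from the Hodge index theorem on a plane section of the braid arrangement. As a consequence, $V^N$ has one dominant irreducible constituent, and this representation of $G_{g-1}$ determines $V$ (Proposition~\ref{propremove}). This is the substitute for the missing gluing axiom. It lets us extract an invariant of three-manifolds from $V$, and later lift an identification from bounded genus back to genus $g$.

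Several of the ideas have precedents. Self-intersection numbers of nodal curves are used to control fundamental groups by Nori \cite{nori}. The passage from $V$ to $V^N$ is modeled on Jacquet functors, and our result parallels the description of small representations of finite classical groups through Weil representations \cite{gh}. Three-manifold invariants are obtained from Heegaard splittings and vacuum vectors in \cite{kohno}. Section~\ref{seccat} uses the universal construction \cite{bhmv} and modularization \cite{bruguieres,mueger}. Its first step, which turns a positive partition function into a monoidal theory by Tannakian reconstruction, is carried out in great generality by McNamara and Wang \cite{mcw}.

The result has three limitations. The bound $g_0$ is not effective. Unitarity is used throughout, so the representations coming from non-semisimple categories are not covered. Finally, we say nothing about unitary representations of exponential dimension that satisfy none of (i)--(iii). We expect that their description requires background charges as in \cite{mw}.

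\section{Preliminaries on mapping class groups and handle slides}\label{secprelim}
All representations are complex, finite-dimensional and unitary. All manifolds are compact and oriented.

We view $\Sigma_n$ as a disk to which $n$ one-holed tori, the \emph{handles}, are attached along consecutive boundary intervals. The $i$-th handle contains a meridian $a_i$ of $H_n$ and a curve $b_i$ meeting $a_i$ once. Let $\lambda$ be the Lagrangian spanned by the $a_i$.

We use \emph{extended} manifolds \cite{turaev,gm}: surfaces carry a Lagrangian, three-manifolds carry an integer weight, and weights add under gluing up to a Maslov index. The extended mapping class group $G_n$ consists of the pairs $(f,w)\in\Map(\Sigma_n)\times\mathbb{Z}$. For $n\ge4$, every projective representation of $\Map(\Sigma_n)$ lifts to $G_n$. Mapping classes preserving $\lambda$ are given weight zero, which makes $\Map(H_n)$ a subgroup of $G_n$. By the parity formula for the Maslov index,
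\[
\sgn(f,w)=(-1)^{w+n-\dim(\lambda\cap f\lambda)}
\]
is a character of $G_n$. It is trivial on $\Map(H_n)$.

Boundary connected sum gives homomorphisms $\otimes:G_k\times G_l\to G_{k+l}$. Unless stated otherwise, $G_{n-k}$ is embedded in $G_n$ as $1\otimes G_{n-k}$, so it acts on the \emph{last} handles. Braiding the first $k$ handles with the next $l$ handles gives $\beta_{k,l}\in\Map(H_{k+l})$, with $\beta_{k,l}(\varphi\otimes\psi)=(\psi\otimes\varphi)\beta_{k,l}$. We write $\beta\in G_n$ for the braiding of the first two handles, and $T\in G_n$ for the Dehn twist about $b_1$ with weight zero.

Gluing two copies of $H_k$ by $\varphi\in G_k$ gives a closed extended manifold $M_\varphi$. We have $M_{\varphi\otimes\psi}=M_\varphi\# M_\psi$, and $M_T=S^3$ for $T\in G_1$.

Attaching 2-handles to $\Sigma_n\times[0,1]$ along $a_1,\dots,a_k$ gives a compression body between $\Sigma_n$ and $\Sigma_{n-k}$. Let $N_k\subset\Map(H_n)$ consist of the mapping classes that extend over it as the identity on $\Sigma_{n-k}$. Put $N=N_1$, and let $N(a_i)$ be the analogous group for the single curve $a_i$. The following facts are standard.

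\begin{lemma}\label{lemslides}
\begin{pnum}
\item The group $N_k$ contains $\Map(H_k)\otimes1$ and $1\otimes N_{k-1}$, and it is normalized by $G_{n-k}$. The stabilizer of the unoriented curve $a_1$ in $G_n$ is $N\rtimes G_{n-1}$.
\item The group $N_k$ is generated by $N(a_1),\dots,N(a_k)$.
\item We have $T^{-1}\in NTN$.
\end{pnum}
\end{lemma}

\begin{proof}
Part (i) follows from the definitions. The weights cause no difficulty, since the Maslov index of Lagrangians containing $a_1,\dots,a_k$ can be computed after surgery on these curves.

For (ii), compare \cite{suzuki,oertel}. Any two complete disk systems of the compression body differ by disk slides, and a transposition of two disks is a composition of three slides. Each slide is realized by moving one foot of a handle. Hence the subgroup generated by the $N(a_i)$ is transitive on ordered disk systems. The stabilizer in $N_k$ of the standard ordered system consists of the framed motions of the $2k$ feet in $\Sigma_{n-k}$ that preserve each pair of feet. It is generated by motions of one pair at a time.

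For (iii), let $T_a$ be the twist about $a_1$. Then $f=(T_aTT_a)^2$ lies in $\Map(H_1)$, and $T^{-1}=T_a^2TT_a^2f^{-1}$ in $\Map(\Sigma_1)$. If all factors are given weight zero, both sides have weight zero.
\end{proof}

The group $1\otimes N$ is a proper subgroup of $N(a_2)$, because it does not move the feet of the second handle over the first handle. This makes little difference for fixed spaces:

\begin{lemma}\label{lemindep}
For $n\ge 2$ and every representation $V$ of $G_n$, the codimension of $V^{N(a_2)}$ in $V^{1\otimes N}$ is at most $\dim V/(n-1)$.
\end{lemma}

\begin{proof}
For $2\le j\le n$, let $L_j\subset N$ consist of the elements supported on the disk and the handles $1$ and $j$. Let $K_j\subset N$ consist of those supported away from the handle $j$. The $L_j$ generate $N$, and $L_j\subset K_i$ for $i\ne j$.

Suppose that $v_j\in V^{K_j}$ and $\sum_jv_j\in V^N$. Then $v_j$ is also fixed by $L_j$, and hence by $N$. Therefore the $n-1$ subspaces $V^{K_j}/V^N$ of $V/V^N$ are linearly independent. Each pair $(N,K_j)$ is conjugate by a braid to $(N(a_2),1\otimes N)$.
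\end{proof}

We also need some properties of the Reshetikhin-Turaev theory of a unitary modular category $\cat{A}$ \cite{turaev}. Put $D=\sqrt{\dim\cat{A}}$, and let $Z_\cat{A}$ be the invariant of closed extended manifolds, normalized by $Z_\cat{A}(S^3)=D^{-1}$.
\begin{itemize}
\item The normalized empty skein in $\SkA(H_k;I)$ has the matrix coefficient $\varphi\mapsto D^{k-1}Z_\cat{A}(M_\varphi)$.
\item By factorization, the restriction of $\SkA(H_n;X)$ to $G_k\otimes1$ or to $1\otimes G_k$ is a direct sum of representations $\SkA(H_k;Y)$.
\end{itemize}

\section{An estimate from the Hodge index theorem}
We begin with the braid group $B_m$. An \emph{arc} is an isotopy class of unoriented embedded arcs that join two of the $m$ marked points and avoid the others.

\begin{proposition}\label{propbraid}
Let $m\ge5$, and let $W$ be a representation of $B_m$ without non-zero invariant vectors in which $\sigma_1$ and $\sigma_1\sigma_2$ have finite order. Let $c\mapsto w_c\in W$ be an equivariant function on arcs. Then, for disjoint arcs $c$ and $c'$,
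\[
\langle w_c,w_{c'}\rangle\le\frac{2}{m-2}\,\|w_c\|^2\ .
\]
\end{proposition}

\begin{proof}
The braid group is transitive on ordered pairs of disjoint arcs. Hence $\rho=\langle w_c,w_{c'}\rangle$ is real and independent of the pair. We may assume $\|w_c\|=1$. We may also assume that the center of $B_m$ acts trivially, since it fixes all $w_c$.
\begin{pnum}
\item \emph{The surface.} Intersect the hyperplanes $z_i=z_j$ in $\mathbb{P}(\C^m/\C(1,\dots,1))$ with a generic plane. This gives $\binom m2$ lines, with a triple point for each triple of indices and a double point for each two disjoint pairs of indices. Let $X$ be the blow-up of the plane at the triple points, and let $\ell_{ij}$ be the strict transforms of the lines. Then $\ell_{ij}^2=1-(m-2)=3-m$. Two different $\ell_{ij}$ meet once if their index pairs are disjoint, and they are disjoint otherwise.

Let $X^\circ$ be the complement of the $\ell_{ij}$ and the exceptional curves. By the Lefschetz theorem, $\pi_1(X^\circ)$ surjects onto the pure braid group modulo its center. So $W$ defines a unitary local system on $X^\circ$. Its monodromies around the boundary divisors are conjugates of $\sigma_1^2$ and $(\sigma_1\sigma_2)^3$, and they have finite order.

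\item \emph{The class.} Near $\ell_{ij}$, including its intersection points with the other divisors, all ratios $|z_i-z_j|/|z_i-z_k|$ with $k\ne i,j$ are small. The straight segment from $z_i$ to $z_j$ is then an arc. It gives a flat section $w_{ij}$ of $W$ on the part of $X^\circ$ near $\ell_{ij}$. Near a double point we have $\langle w_{ij},w_{kl}\rangle=\rho$.

Choose real closed $(1,1)$-forms $\alpha_{ij}$ that represent $\ell_{ij}$ and are supported in small neighborhoods of these curves. Then $\alpha=\sum_{i<j}w_{ij}\alpha_{ij}$ is a closed $W$-valued $(1,1)$-form, and
\begin{equation}\label{eqnsquare}
\int_{X^\circ}\langle\alpha\wedge\alpha\rangle=\binom m2\left(3-m+\binom{m-2}{2}\rho\right)\ .
\end{equation}
It remains to show that this number is not positive.

\item \emph{The sign.} By Selberg's lemma, the monodromy group has a torsion-free normal subgroup of finite index. Let $Y$ be a smooth projective compactification of the corresponding cover of $X^\circ$, with a morphism $f:Y\to X$. The local monodromy groups on $X$ are finite, since the boundary has normal crossings. Hence those on $Y$ are trivial. The local system therefore extends to $Y$, and $f^*\alpha$ extends smoothly.

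On $Y$, write $W=W_0\oplus W_1$, where $W_0$ is constant and $W_1$ has no flat sections. Write $f^*\alpha=\alpha_0+\alpha_1$ accordingly. Since $H^4(Y;W_1)=0$, the class of $\alpha_1$ is primitive. The Hodge-Riemann relations, which hold for unitary local systems on compact K\"ahler manifolds, give $\int_Y\langle\alpha_1\wedge\alpha_1\rangle\le0$.

Let $h$ be the pullback of the Fubini-Study form of the plane. The functional $u\mapsto\int_Y\langle u,\alpha_0\rangle\wedge h$ on $W_0$ is invariant under the deck group. So it is determined by its values on vectors $u$ fixed by the pure braid group. On these it equals $\deg f\cdot\sum_{i<j}\langle u,w_{ij}\rangle$. This expression is $B_m$-invariant and hence zero. Since $\int_Y h^2>0$, the classical Hodge index theorem gives $\int_Y\langle\alpha_0\wedge\alpha_0\rangle\le0$. Thus \eqref{eqnsquare} is not positive.\qedhere
\end{pnum}
\end{proof}

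For a representation $U$ of $\Map(\Sigma_n)$, let $P$ be the orthogonal projection onto the invariant vectors. For a non-separating curve $a$, let $P_a$ be the projection onto the vectors fixed by the stabilizer of $a$.

\begin{theorem}\label{thmangle}
Let $n\ge3$, and let $U$ be a representation of $\Map(\Sigma_n)$. If $a$ and $a'$ are disjoint curves whose union is non-separating, and if $b$ meets $a$ once, then
\[
\|P_aP_{a'}-P\|\le\frac3n\ ,\qquad \|P_aP_b-P\|\le\delta_n:=\frac{2}{\sqrt n}\ .
\]
\end{theorem}

\begin{proof}
We may assume $P=0$. A unit vector $\xi_a\in P_aU$ extends to an equivariant function $d\mapsto\xi_d$ on non-separating curves. The number $\rho=\langle\xi_a,\xi_{a'}\rangle$ is real and independent of the pair $(a,a')$.

Put $m=2n+2$. Let $\Omega$ be the set of $m$-tuples of transpositions in $S_3$ with product $(123)$, so that $|\Omega|=3^{m-1}$. Each $\omega\in\Omega$ defines a threefold cover of the disk with $m$ simple branch points, which we identify with $\Sigma_n$. Braids permute $\Omega$ and lift to diffeomorphisms between these covers. This makes $W=\bigoplus_{\omega\in\Omega}U$ a representation of $B_m$.

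The stabilizer of each $\omega$ surjects onto $\Map(\Sigma_n)$ \cite{mm}, so $W$ has no invariant vectors. Suitable powers of $\sigma_1$ and $\sigma_1\sigma_2$ lift to products of commuting Dehn twists. For $n\ge3$, Dehn twists have finite order in every unitary representation \cite{as}. Hence Proposition~\ref{propbraid} applies to $W$.

The preimage of an arc $c$ contains a circle exactly if the monodromies at its two ends agree. This circle is non-separating, and so is the union of the circles over two disjoint arcs. Indeed, the cover of the complement of the arcs is connected, because the boundary monodromy is a 3-cycle. Let the $\omega$-component of $w_c$ be $\xi_d$ if there is such a circle $d$, and zero otherwise. The condition $\omega_1=\omega_2$ holds for one third of $\Omega$. Together with $\omega_3=\omega_4$, it holds for one ninth. Proposition~\ref{propbraid} gives $\rho/9\le\frac1n\cdot\frac13$, that is, $\rho\le3/n$.

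From $\|\sum_i\xi_{a_i}\|^2\ge0$ we also get $\rho\ge-1/(n-1)$. If $\varphi$ exchanges $a$ and $a'$, then $P_a\varphi P_a$ is self-adjoint, and we have just bounded its quadratic form. This proves the first inequality.

For the second one, choose $n$ disjoint curves $d_1,\dots,d_n$ with non-separating union, each meeting $a$ once. The stabilizer of $a$ is transitive on curves meeting $a$ once. Hence $P_a\xi_b=P_a(\frac1n\sum_j\xi_{d_j})$, and the square of the norm of this average is at most $1/n+3/n$.
\end{proof}

\section{Removing a handle}\label{secremove}
Let $V$ be an irreducible representation of $G_n$, with $n\geq 3$. Write $\tau=\tr/\dim V$ and $\|y\|_2^2=\tau(y^*y)$. The center of $G_n$ acts by scalars, so $\End(V)$ is a representation of $\Map(\Sigma_n)$.

Let $y$ and $y'$ be $G_{n-1}$-equivariant endomorphisms of $V^N$, extended by zero. By Lemma~\ref{lemslides}~(i), they are fixed by the stabilizer of $a_1$. Theorem~\ref{thmangle} and Schur's lemma give
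\begin{align}
|\tau(y'\beta y\beta^{-1})-\tau(y')\tau(y)|&\le\tfrac3n\|y\|_2\|y'\|_2\ ,\label{eqndisjoint}\\
|\tau(y'TyT^{-1})-\tau(y')\tau(y)|&\le\delta_n\|y\|_2\|y'\|_2\ .\label{eqndual}
\end{align}
The operator $eTe$ commutes with $G_{n-1}$, and it is self-adjoint by Lemma~\ref{lemslides}~(iii). Decompose $V^N=\bigoplus_jW_j$ orthogonally into irreducible representations of $G_{n-1}$ on which $eTe$ acts by real scalars $s_j$. Put $t_j=\dim W_j/\dim V$.

\begin{lemma}\label{lemdominant}
We have $|s_j^2-t_j|\le\delta_n$ for all $j$. If $\tau(e)\ge4\delta_n$, then there is an index $j$ with $t_j\ge\tau(e)-\delta_n$.
\end{lemma}

\begin{proof}
For the first assertion, apply \eqref{eqndual} with $y=y'$ the projection onto $W_j$.

Now let $y$ be the projection onto any sum of the $W_j$, and let $y'=e-y$. Then $y'Ty=0$, so \eqref{eqndual} gives $\tau(y)\tau(y')\le\delta_n^2$. One of $\tau(y)$ and $\tau(y')$ is at least $2\delta_n$, so the other one is at most $\delta_n/2$. The partial sums of the $t_j$ must therefore jump from at most $\delta_n/2$ to at least $\tau(e)-\delta_n/2$.
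\end{proof}

\begin{definition}
If $\tau(e)\ge4\delta_n$, we call the summand from Lemma~\ref{lemdominant} the \emph{reduction} $\theta V\subset V$. We write $s(V)$ for the eigenvalue of $eTe$ on it. For $0<\eps\le1$, let $\cat{R}_n(\eps)$ be the set of isomorphism classes of irreducible representations of $G_n$ with $\|eTe\|^2\ge\eps$. Fix $n_0=n_0(\eps)$ with $\delta_{n_0}\le\eps^2/100$.
\end{definition}

The reduction has larger dimension than its complement in $V^N$, so it has multiplicity one in $V^N$. If $n\ge n_0$ and $V\in\cat{R}_n(\eps)$, then Lemma~\ref{lemdominant} shows that $\theta V$ exists and that
\begin{equation}\label{eqnratio}
|s(V)|=\|eTe\|\ ,\qquad\Big|\frac{\dim\theta V}{\dim V}-s(V)^2\Big|\le\delta_n\ ,\qquad\dim\theta V\ge\frac\eps2\dim V\ .
\end{equation}

\begin{proposition}\label{propremove}
Let $n>n_0$ and $V\in\cat{R}_n(\eps)$.
\begin{pnum}
\item We have $\theta V\in\cat{R}_{n-1}(\eps)$ and $s(\theta V)=s(V)$.
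\item The map $\theta:\cat{R}_n(\eps)\to\cat{R}_{n-1}(\eps)$ is injective.
\item For $k\le n-n_0$, the subspace $\theta^kV\subset V$ is fixed pointwise by $N_k$.
\item Let $\Pi$ and $\Pi'$ be the projections onto $\theta V$ and $\theta^2V$. The rank of $\Pi\beta\Pi-\Pi'$ is at most $3\delta_{n-1}\dim V$.
\end{pnum}
\end{proposition}

\begin{proof}
\begin{pnum}
\item Let $e_2=\beta e\beta^{-1}$, and let $e_2'\ge e_2$ be the projection onto $V^{1\otimes N}$. The latter commutes with $\Pi$. By \eqref{eqndisjoint},
\[
\frac{\dim(\theta V)^N}{\dim\theta V}=\frac{\tau(\Pi e_2')}{\tau(\Pi)}\ge\frac{\tau(\Pi e_2)}{\tau(\Pi)}\ge\tau(e)-\frac4n\ge\frac{3\eps}4\ .
\]
Hence $\theta^2V$ exists and has dimension at least $\frac{\eps^2}{4}\dim V$.

The projection $e_2'-e_2$ commutes with $G_{n-2}$. By Lemma~\ref{lemindep}, its rank is smaller than the dimension of the irreducible representation $\theta^2V$. It therefore vanishes on $\theta^2V$. So $\theta^2V$ is fixed by $N(a_1)$ and $N(a_2)$, and hence by $\beta\in N_2$. Since $\beta T\beta^{-1}=1\otimes T$, a unit vector $v\in\theta^2V$ satisfies
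\[
s(V)=\langle Tv,v\rangle=\langle(1\otimes T)v,v\rangle=s(\theta V)\ .
\]

\item Let $y:\theta V\to\theta V'$ be a unitary isomorphism of representations, extended by zero. Then $V$ and $V'$ have the same central character. So $\Hom(V,V')$ is a representation of $\Map(\Sigma_n)$, and $y$ is fixed by the stabilizer of $a_1$. We have
\[
|\langle TyT^{-1},y\rangle|=|s(V)s(V')|\,\|y\|_2^2>\delta_n\|y\|_2^2\ .
\]
By Theorem~\ref{thmangle}, $\Hom(V,V')$ has a non-zero invariant vector. Thus $V\cong V'$.

\item Apply the proof of (i) to $\theta^{i-1}V$ for $1\le i<k$. It shows that $\theta^kV$ is fixed by the braiding of the handles $i$ and $i+1$. Being fixed by $N(a_1)$, it is then fixed by all $N(a_i)$ with $i\le k$. Now use Lemma~\ref{lemslides}~(ii).

\item In the sequence $\Pi\beta\Pi\beta^{-1}$, $\Pi e_2$, $\Pi e_2'$, $\Pi'$, consecutive terms differ by operators of rank at most $\delta_{n-1}\dim V$. Multiply by $\beta$ on the right and use $\Pi'\beta=\Pi'$.\qedhere
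\end{pnum}
\end{proof}

Since $s(V)$ is preserved exactly, the errors $\delta_n$ do not accumulate when $\theta$ is iterated. We use this to treat handlebody invariant vectors.

\begin{proposition}\label{propgrowth}
For every $c>1$ there is $\eps>0$ such that, for large $g$, every irreducible representation of $G_g$ of dimension at most $c^g$ with a non-zero $\Map(H_g)$-invariant vector belongs to $\cat{R}_g(\eps)$.
\end{proposition}

\begin{proof}
Put $A=c^3+1$, $\eps=1/(2A)$ and $m=\lfloor g/2\rfloor$. Take $g$ so large that $m\ge n_0(\eps/4)$. Since $c^g<A^{g-m}$, it suffices to prove the following statement by induction on $n>m$:
\begin{quote}
If $V$ is an irreducible representation of $G_n$ with $\dim V<A^{n-m}$, and if $v\neq0$ is fixed by $N_{n-m}$, then $V\in\cat{R}_n(\eps)$, and $v$ has a non-zero component in $\theta V$.
\end{quote}
Let $E\subset V^N$ be the $G_{n-1}$-subrepresentation generated by $v$. Suppose first that $E$ has an irreducible summand of dimension at least $\dim V/A$. By Lemma~\ref{lemdominant}, this summand is $\theta V$, and $s(V)^2\ge1/A-\delta_n\ge\eps$. The statement follows. This case includes $n=m+1$.

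Otherwise, the induction hypothesis applies to every irreducible summand $W$ of $E$, and to the image of $v$ under any non-zero equivariant map $E\to W$. Choose $W$ with $\dim\theta W$ maximal. The $G_{n-2}$-subrepresentation generated by $v$ then contains a copy $Y$ of $\theta W$. Like $v$, it is fixed pointwise by $N_2$.

Let $f:E\to W'$ be equivariant, with $W'$ irreducible and $f(Y)\ne0$. Then $f(Y)$ is an irreducible summand of $(W')^N$ of dimension at least $\dim\theta W'$. Hence $f(Y)=\theta W'$, and $W'\cong W$ by Proposition~\ref{propremove}~(ii). So $Y$ lies in the isotypic component $W\otimes\C^r$ of $E$, and there it is the tensor product of $\theta W$ with a line. Consequently $Y$ lies in one irreducible copy of $W$. Let $y$ be the projection onto this copy.

Since $\beta$ fixes $Y$, the images of both $y$ and $\beta y\beta^{-1}$ contain $Y$. Now \eqref{eqnratio} and \eqref{eqndisjoint} give
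\[
(\eps-\delta_{n-1})\,\tau(y)\le\frac{\dim Y}{\dim V}\le\tau(y\beta y\beta^{-1})\le\tau(y)^2+\frac3n\tau(y)\ .
\]
Thus $\tau(y)\ge\eps/2$. By Lemma~\ref{lemdominant}, the image of $y$ is $\theta V$, and $V\in\cat{R}_n(\eps/4)$. Proposition~\ref{propremove}~(i) gives $s(V)=s(W)$, so in fact $V\in\cat{R}_n(\eps)$. Finally, $\theta V\subset E$ shows that $v$ has a non-zero component in $\theta V$.
\end{proof}

\section{From positive invariants of three-manifolds to modular categories}\label{seccat}
This section is independent of the previous two. Let $\K$ be $\C$ or an ultrapower of $\C$. It is an algebraically closed field with a conjugation whose fixed field is real closed, so positivity makes sense. \emph{Tubing} a three-manifold means removing two balls and identifying the resulting spheres.

\begin{definition}\label{defpositive}
A $\K$-valued invariant $Z$ of closed extended three-manifolds is called \emph{positive} if there are $D,\zeta\in\K$ with $D>0$ and a real number $C$ such that the following hold:
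\begin{pnum}
\item $Z$ is multiplicative under disjoint union, and $Z(S^3)=D^{-1}$. Tubing multiplies $Z$ by $D$. Raising the weight by one multiplies $Z$ by $\zeta$.
\item For every closed extended surface $\Sigma$ of total genus $k$, the form $(M,M')\mapsto Z(\overline{M'}\cup_\Sigma M)$ on the span of the manifolds bounded by $\Sigma$ is Hermitian, positive semidefinite and of rank at most $C^k$.
\end{pnum}
\end{definition}

We will use Deligne's theorem \cite{deligne} in the following form. Consider a semisimple rigid symmetric category over $\K$ with simple unit, in which the length of $Y^{\otimes n}$ grows at most exponentially for each $Y$, and in which all non-zero objects have positive dimension. Such a category is the representation category of a proreductive group. Indeed, Deligne provides a fiber functor to super vector spaces. Positivity excludes odd parts, since a sufficiently high exterior power of any object has dimension zero and must therefore vanish.

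\begin{proposition}\label{proppositive}
A positive invariant takes its values in $\C$, and it equals $Z_\cat{A}$ for a unitary modular category $\cat{A}$ of dimension $D^2$.
\end{proposition}

\begin{proof}
\begin{pnum}
\item \emph{A field theory.} Linearize the extended cobordism category. Divide by the morphisms all of whose closures have invariant zero, and add direct sums and summands. Call the result $\cat{S}$. Its morphism spaces are finite-dimensional, and reflection of cobordisms gives an involution with $\tr(f^*f)>0$ for $f\ne0$. Hence $\cat{S}$ is semisimple, with positive dimensions. The rank bound gives the growth condition. So there is a fiber functor $\cat{Z}$ identifying $\cat{S}$ with the representations of a proreductive group $\mathsf{G}$.

\item \emph{The labels.} Give $S^1\times S^1$ the Lagrangian spanned by the second factor. Products of surfaces with this factor make $A=\cat{Z}(S^1\times S^1)$ a commutative Frobenius algebra. No Maslov terms occur here, since reflecting the second factor preserves all Lagrangians involved and reverses the intersection form.

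The algebra $R_m=(A^{\otimes m})^{\mathsf{G}}$ acts faithfully by multiplication on the union of $m$ tori, seen as an object of $\cat{S}$. Its image is closed under the involution. So $R_m$ is reduced, and its idempotents are self-adjoint. The nilradical $\mathfrak n$ of $A$ is $\mathsf{G}$-stable. If it were non-zero, the self-duality of $A$ would give a non-zero nilpotent element in $(\mathfrak n\otimes A)^{\mathsf G}\subset R_2$. Therefore $A$ is semisimple.

Let $p_i$, for $i$ in a finite set $\mathbb{I}$, be the primitive idempotents of $A$, and let $\chi_i$ be its characters. The counit has the form $\sum_i\mu_i\chi_i$. The $\mu_i$ are constant on $\mathsf{G}$-orbits. Their sum over an orbit is the squared norm of a non-zero self-adjoint idempotent of $R_1$. Hence $\mu_i>0$. Put $d_i=D\sqrt{\mu_i}$.

\item \emph{A link invariant.} Let $L$ be an oriented framed link in a closed extended manifold $M$, with components colored by $i_1,\dots,i_m\in\mathbb{I}$. Give its exterior the weight of $M$, and parametrize the boundary tori so that the meridians are the second factors. This defines $[M\setminus L]\in R_m$. Put
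\[
J(M,L)=\big(\sqrt{\mu_{i_1}}\chi_{i_1}\otimes\dots\otimes\sqrt{\mu_{i_m}}\chi_{i_m}\big)[M\setminus L]\ .
\]
Then $J$ is multiplicative under disjoint union, reflection conjugates it, and tubing away from $L$ multiplies it by $D$. The unit, the counit and the (co)multiplication of $A$ give three further rules:
\begin{enumerate}[label=(\alph*)]
\item The $i$-colored unknot in $S^3$ has the value $d_i/D$.
\item Surgery along a component has the same effect as coloring it by $D^{-1}\sum_id_i\,i$.
\item Let $(M,L)$ arise from $(M',L')$ by tubing at two points of $L'$ and reconnecting the strands according to their orientations. If the two strands through the new sphere have different colors, then $J(M,L)=0$. If both have the color $i$, then $J(M,L)=(D/d_i)J(M',L')$.
\end{enumerate}
For (c), note that the exterior of $L$ arises from that of $L'$ by identifying two meridional annuli. This is composition with the multiplication or with the comultiplication $p_i\mapsto\mu_i^{-1}p_i\otimes p_i$. The weights can be compared after refilling the link. No Maslov term appears then, because the kernel of the filling is the chosen Lagrangian.

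\item \emph{A ribbon category.} Consider colored oriented framed tangles in connected extended manifolds whose boundary is that of a cube. They form a ribbon category. Linearize it, evaluate closed tangles by $D\cdot J$, and divide by the morphisms all of whose closures vanish. Add direct sums and summands, and call the result $\cat{T}$. It is generated by objects $X_i$ of dimension $d_i$ and their duals.

We claim that the form $J(\overline{t'}\cup t)$ on tangles with a fixed boundary is positive semidefinite, and that its rank is at most exponential in the number of endpoints. Adding to all tangles one trivial arc of each color multiplies the form by $\prod_id_i$, so we may assume that every color occurs on an arc. By (c), tubing two strands of the same color changes a tangle by a positive scalar. With such moves we merge all closed components into arcs, and we arrange that all tangles connect the endpoints in the same way.

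If there are $k$ arcs, the exteriors $E_t$ are now bounded by one surface $\Sigma$ of genus $k$. We give it the Lagrangian spanned by the meridians of the arcs. Drilling these meridians out of $\Sigma\times[0,1]$ and gluing in an element of $R_k$ defines a $*$-homomorphism $O:R_k\to\End_\cat{S}(\Sigma)$. The exterior of $\overline{t'}\cup t$ is the union of $E_t$, the drilled cylinder and $\overline{E_{t'}}$.

Up to a fixed positive factor, $J$ is the pairing of this exterior with $p_{i_1}\otimes\dots\otimes p_{i_k}$. The exterior is $\mathsf{G}$-invariant, so we may average this idempotent over its finite orbit. With $p\in R_k$ the sum over the orbit, we obtain
\[
J(\overline{t'}\cup t)=\kappa\,\langle O(p)E_t,E_{t'}\rangle
\]
for a constant $\kappa>0$. Since $O(p)$ is an orthogonal projection, the claim follows from Definition~\ref{defpositive}~(ii). Hence $\cat{T}$ is semisimple, with positive dimensions and at most exponential growth.

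\item \emph{Modularization.} For $Y\in\cat{T}$, let $\pi_Y$ be $D^{-1}$ times the identity of $Y$ with $0$-surgery on a circle around it. By (b), this is encircling by $D^{-2}\sum_id_iX_i$. In particular, $\pi$ is natural. It is the identity on the unit, so $\sum_id_i^2=D^2$.

Sliding a strand over the surgery circle shows that the image of $\pi_Y$ double braids trivially with every object. This implies $\pi_Y^2=\pi_Y$. A Rolfsen twist along the circle shows that the ribbon twist is trivial on this image. The objects with $\pi_Y=1$ therefore form a symmetric tensor subcategory $\cat{E}$ to which Deligne's theorem applies.

Let $F:\cat{T}\to\cat{A}$ be the de-equivariantization by $\cat{E}$ \cite{bruguieres,mueger}. It is the free module functor for the regular algebra in the ind-completion of $\cat{E}$, and $\cat{A}$ consists of the summands of free modules. It is a faithful ribbon functor that sends $\cat{E}$ to sums of copies of the unit, and
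\[
\dim\Hom_\cat{A}(FY,FY')=\tr\pi_{Y'\otimes Y^\vee}\ .
\]
For $Y=X_i$ and $Y'=X_j$, this trace is the value of $J$ on two opposite fibers in $S^2\times S^1$. By (a) and (c), it equals $\delta_{ij}$.

For a simple $Y\in\cat{T}$, rule (b) and the cancellation of a $0$-framed Hopf link give $\sum_id_i\tr\pi_{Y\otimes X_i^\vee}=\dim Y\ne0$. So $Y$ is a summand of $E\otimes X_i$ for some $E\in\cat{E}$ and some $i$. It follows that $\cat{A}$ is a ribbon fusion category with simple objects $FX_i$. If $FX_i$ double braids trivially with all objects, then $\pi_{X_i}=1$, so $FX_i$ is the unit. Thus $\cat{A}$ is modular, of dimension $D^2$.

Rule (b) is now the Reshetikhin-Turaev surgery formula. Applied to the unknot with framing one, it also identifies $\zeta$. Hence $Z=Z_\cat{A}$.

\item \emph{Descent to $\C$.} By Ocneanu rigidity \cite{eno}, $\cat{A}$ is defined over the algebraic numbers. So $D$, $\zeta$ and all values of $Z$ lie in $\C\subset\K$. Repeat the construction over $\C$. Then $\cat{T}$ is a unitary ribbon category, and its de-equivariantization is unitary as well \cite{mueger}.\qedhere
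\end{pnum}
\end{proof}

\section{The classification result}
Fix $\eps$, a non-principal ultrafilter on the natural numbers, and a sequence $V^{(i)}\in\cat{R}_{g_i}(\eps)$ with $g_i\to\infty$ and $s(V^{(i)})>0$. The phrase `almost all $i$' refers to the ultrafilter. Let $\K$ be the corresponding ultrapower of $\C$. We work in $\K$ rather than with limits because an equality in $\K$ is an exact equality for almost all $i$.

We mostly suppress the index $i$. For $n_0\le n\le g$, put $V_n=\theta^{g-n}V$. Let $\iota:V_{n-1}\to V_n$ be the inclusion, and put $D=1/s(V)$. For $m\ge n_0$ and $\varphi\in G_{k+m}$, consider
\begin{equation}\label{eqnheegaard}
D^k(\iota^*)^k\,\varphi\,\iota^k\in\End(V_m)\ .
\end{equation}
By Proposition~\ref{propremove}, this operator depends only on the double coset $N_k\varphi N_k$, and it does not change when $\varphi$ is replaced by $T\otimes\varphi$. Now $\varphi$ describes a Heegaard splitting of a cobordism from $\Sigma_m$ to itself, and these two moves are isotopy and stabilization. By the Reidemeister-Singer theorem, two splittings of the same extended cobordism give the same operator \eqref{eqnheegaard} for almost all $i$.

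For $\varphi\in G_k$, Schur's lemma shows that $(\iota^*)^k(\varphi\otimes1)\iota^k\in\End(V_m)$ is a scalar $z(\varphi)$.

\begin{proposition}\label{propinvariant}
The formula $Z(M_\varphi)=D^{k-1}z(\varphi)\in\K$ for $\varphi\in G_k$, extended multiplicatively to disjoint unions, defines a positive invariant.
\end{proposition}

\begin{proof}
The scalar of $\varphi$ at level $m+1$ is the scalar of $\varphi\otimes1\in G_{k+1}$ at level $m$. The scalar of $\varphi$ at level $m$ is that of $1\otimes\varphi\in G_{k+1}$ at level $m$. These two elements are conjugate in $G_{k+1}$ by an element of $\Map(H_{k+1})$, so $z$ does not depend on $m$. It follows that $z(\varphi\otimes\psi)=z(\varphi)z(\psi)$.

Since $z(T)=D^{-1}$, the Reidemeister-Singer theorem shows that $Z$ is well defined. We have $Z(M\#M')=D\,Z(M)Z(M')$ and $Z(S^2\times S^1)=1$. The weight acts through the central character of $V$. This proves Definition~\ref{defpositive}~(i).

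For positivity, take $m=\lfloor g/2\rfloor$ and a fixed integer $r\geq 1$. We claim that for almost all $i$
\begin{equation}\label{eqncommute}
\iota\,\iota^*=\iota^*\beta\,\iota\qquad\text{on the $V_m$-isotypic component of $V_{m+r}$}\ .
\end{equation}
The difference of the two sides commutes with $G_m$. By Proposition~\ref{propremove}~(iv), its rank is at most $3\delta_m\dim V_{m+r+1}$. For large $m$, this is less than $\dim V_m$, because $\dim V_m\ge(\eps/2)^{r+1}\dim V_{m+r+1}$. As $V_m$ is irreducible, \eqref{eqncommute} follows.

Read $\iota$ as the attachment of a 1-handle and $\iota^*$ as the attachment of a 2-handle. Then \eqref{eqncommute} and the equivariance $\iota\varphi=(1\otimes\varphi)\iota$ are the moves that put all 1-handles of a handle decomposition before its 2-handles.

A connected extended manifold $M$ with boundary $\partial H_k$ is obtained from some $H_{k+l}$ by applying an element $\varphi\in G_{k+l}$ and attaching 2-handles along $a_1,\dots,a_l$. Choose such a presentation and put
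\[
v_M=D^l(\iota^*)^l(\varphi\otimes1)\iota^{k+l}\in\Hom_{G_m}(V_m,V_{m+k})\ .
\]
The above moves turn $v_{M'}^*v_M$ into the expression for a Heegaard splitting of $\overline{M'}\cup M$ of genus $k+l+l'$. Therefore
\[
v_{M'}^*v_M=D^{1-k}Z(\overline{M'}\cup M)\ .
\]
Up to a positive factor, the form in Definition~\ref{defpositive}~(ii) is thus a Gram matrix in a Hilbert space of dimension at most $\dim V_{m+k}/\dim V_m\le(2/\eps)^k$.

The general case reduces to this one. We make $M$ connected by tubing, and we make $\Sigma$ connected by attaching a fixed collection of 1-handles. Both operations change $\overline{M'}\cup M$ only by tubings.
\end{proof}

By Proposition~\ref{proppositive}, we have $Z=Z_\cat{A}$ for a unitary modular category $\cat{A}$. In particular, $s(V^{(i)})=(\dim\cat{A})^{-1/2}$ for almost all $i$. The invariant $Z$ was computed on the handles that we removed. The next result shows that it also controls the handles that remain.

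\begin{proposition}\label{propzigzag}
Fix $h\ge n_0$. For almost all $i$, the representation $V_h$ is a summand of $\SkA(H_h;X)$ for some simple $X\in\cat{A}$.
\end{proposition}

\begin{proof}
The product $\Sigma_h\times[0,1]$ is a handlebody of genus $2h$. Choose $u\in G_{2h}$ such that filling $\Sigma_{2h}$ by $H_{2h}$ through $u$ gives this product, with the two blocks of $h$ handles as its two ends. Define isometries $V_h\to V_{3h}$ by
\[
x=(u\otimes1)\,\iota^{2h}\ ,\qquad x'=(1\otimes u)\,\beta_{2h,h}\,\iota^{2h}\ .
\]
The map $x'$ intertwines $V_h$ with the action of $G_h$ on the \emph{first} $h$ handles.

The operator $D^{2h}x'^*x$ has the form \eqref{eqnheegaard}. In its cobordism, one product region joins the first block to the second, and another one, on the opposite side of the Heegaard surface, joins the second block to the third. So the cobordism arises from $\mathbb{D}^2\times[0,1]$ by replacing a neighborhood of an unknotted zigzag arc with $\Sigma_h\times[0,1]$. It is therefore a mapping cylinder, and it has a splitting with $k=0$. Hence $x'^*x$ is invertible for almost all $i$.

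Let $v\in V_h$ be a unit vector, and let $E$ be the representation generated by $xv$ under $G_h\otimes1$. Since $x'^*xv\ne0$, it contains $V_h$. It lies in the image of evaluation at $v$ on $\Hom_{G_h}(V_h,V_{3h})$, so $\dim E\le(2/\eps)^{2h}$. The matrix coefficient of $xv$ is
\[
\varphi\longmapsto z\big(u^{-1}(\varphi\otimes1)u\big)\ .
\]
For each fixed $\varphi\in G_h$ and almost all $i$, this equals the matrix coefficient of $u$ applied to the normalized empty skein in $\SkA(H_{2h};I)$.

The group $G_h$ is finitely generated. A matrix coefficient of a $d$-dimensional representation that vanishes on all words of length at most $d$ vanishes identically. As the dimensions are bounded independently of $i$, the two matrix coefficients agree on all of $G_h$ for almost all $i$. So $E$ embeds into the restriction of $\SkA(H_{2h};I)$ to $G_h\otimes1$. Factorization finishes the proof.
\end{proof}

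We can now prove the main result.

\begin{theorem}[Classification result]\label{thmmain}
For every $c>1$ there are an integer $g_0$ and a finite list of unitary modular categories with the following property. Let $g\ge g_0$, and let $V$ be an irreducible finite-dimensional unitary representation of $G_g$ that satisfies one of these conditions:
\begin{pnum}
\item $\dim V\le c^g$, and $V$ contains a non-zero vector fixed by $\Map(H_g)$.
\item $\dim V^N\ge c^{-1}\dim V$.
\item $\|eTe\|^2\ge c^{-1}$.
\end{pnum}
Then $V$ or $V\otimes\sgn$ is a direct summand of $\SkA(H_g;X)$ for a category $\cat{A}$ on the list and a simple object $X\in\cat{A}$. Moreover,
\[
\|eTe\|^{-2}=\dim\cat{A}\ ,\qquad \dim V=(\dim\cat{A})^{g}\exp\big(O(\sqrt g)\big)\ ,
\]
and the number of isomorphism classes of such $V$ is bounded independently of $g$.
\end{theorem}

\begin{proof}
By Proposition~\ref{propgrowth} and Lemma~\ref{lemdominant}, there is $\eps=\eps(c)$ such that each of the three conditions implies $V\in\cat{R}_g(\eps)$ for large $g$. Tensoring with $\sgn$ preserves $V^N$ and changes the sign of $s(V)$. So it suffices to treat the elements of $\cat{R}_g(\eps)$ with $s(V)>0$.

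For a unitary modular category $\cat{A}$ and $n\ge n_0$, let $\Lambda_n(\cat{A})\subset\cat{R}_n(\eps)$ consist of the representations with $s=(\dim\cat{A})^{-1/2}$ that occur in $\SkA(H_n;X)$ for some simple $X$. This is a finite set. By factorization and Proposition~\ref{propremove}, reduction gives injections $\Lambda_{n+1}(\cat{A})\to\Lambda_n(\cat{A})$. They must be bijections for all $n$ from some $h(\cat{A})$ on.

By Ocneanu rigidity, there are only countably many unitary modular categories $\cat{A}_1,\cat{A}_2,\dots$. Suppose that no finite list suffices. Then for each $i$ there are $g_i\ge i+n_0$ and $V^{(i)}\in\cat{R}_{g_i}(\eps)$ with $s(V^{(i)})>0$ that lies in none of the sets $\Lambda_{g_i}(\cat{A}_j)$ with $j\le i$.

Let $\cat{A}$ be the category obtained from this sequence, and put $h=h(\cat{A})$. By Proposition~\ref{propzigzag}, we have $\theta^{g_i-h}V^{(i)}\in\Lambda_h(\cat{A})$ for almost all $i$. By the choice of $h$, this representation is also the iterated reduction of an element of $\Lambda_{g_i}(\cat{A})$. Since $\theta$ is injective on all of $\cat{R}_n(\eps)$, that element is $V^{(i)}$. This is a contradiction.

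So for large $g$, each of our representations lies in $\Lambda_g(\cat{A})$ for one of finitely many $\cat{A}$. This gives the formula for $\|eTe\|$. The bound $|\Lambda_g(\cat{A})|\le|\Lambda_{n_0}(\cat{A})|$ limits their number. Finally, $\theta^{g-n_0}V$ ranges over a finite set, so the dimension formula follows from \eqref{eqnratio} and $\sum_{n\le g}\delta_n=O(\sqrt g)$.
\end{proof}

\begin{corollary}\label{corquant}
Let $\eps>0$. For all sufficiently large $g$ and every finite-dimensional unitary representation of $G_g$, each eigenvalue of $eTe$ of absolute value at least $\eps$ is equal to $\pm(\dim\cat{A})^{-1/2}$ for a unitary modular category $\cat{A}$.
\end{corollary}

\begin{proof}
We may assume that the representation $V$ is irreducible. By Lemma~\ref{lemdominant}, the eigenvalue is $s(V)$ once $g$ is large. Now apply Theorem~\ref{thmmain} with condition (iii).
\end{proof}

We close by checking that condition (ii) captures almost all of every quantum representation.

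\begin{proposition}\label{propconverse}
Let $\cat{A}$ be a unitary modular category, let $c>\dim\cat{A}$, and let $X$ be a simple object such that $E_g=\SkA(H_g;X)$ is non-zero for large $g$. Then the irreducible summands $V$ of $E_g$ with $\dim V^N\ge c^{-1}\dim V$ account for a proportion $1-o(1)$ of $\dim E_g$ as $g\to\infty$.
\end{proposition}

\begin{proof}
Let $f_j$ be the projection onto the part of $E_g$ in which $a_j$ carries the unit label. The group $N$ acts trivially on the image of $f_1$. Let $\tau$ be the normalized trace on $E_g$, and put $t=1/\dim\cat{A}$. The Verlinde formula gives
\[
\tau(f_1)=\frac{\dim E_{g-1}}{\dim E_g}\longrightarrow t\ ,\qquad\tau(f_1f_2)=\frac{\dim E_{g-2}}{\dim E_g}\longrightarrow t^2\ .
\]
By Theorem~\ref{thmangle} for $\End(E_g)$, we have $\|Pf_1\|_2^2\le\tau(f_1f_2)+3/g$. Hence $\|Pf_1-t\|_2\to0$.

Decompose $E_g$ orthogonally into irreducible summands $V$ on which $Pf_1$ is a scalar. This scalar is the normalized trace of the compression of $f_1$ to $V$, so it is at most $\dim V^N/\dim V$. It exceeds $c^{-1}$ outside a proportion $o(1)$ of $E_g$.
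\end{proof}

\end{document}
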